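\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{ex}[thm]{Example}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}

\begin{document}
\title{On colengths of products of ideals and Lech's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Minkowski inequality for colengths: if two ideals of an
$n$-dimensional regular local ring have colengths $\binom{s+n-1}{n}$ and
$\binom{t+n-1}{n}$, with $s,t\geq 1$ real, then their product has colength at most
$\binom{s+t+n-1}{n}$. For $n\geq2$, equality holds only for powers of the maximal
ideal. As a consequence we obtain, in every Noetherian local ring, the sharp forms of
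Lech's inequality proposed in the work of Huneke, Smirnov and Validashti.
\end{abstract}
\maketitle

\section{Introduction}

We study the multiplicity $e(I)$ and the colength $\ell(R/I)$ of an $\m$-primary ideal
$I$ in a Noetherian local ring $(R,\m)$ of dimension $n\geq1$. The basic relation
between them is the inequality
\[
 e(I)\leq n!\,e(R)\,\ell(R/I),
\]
proved by Lech in \cite{Lech}. It was applied to the stability of projective varieties
in \cite{Mum}, and asymptotic and uniform improvements for singular rings were found in
\cite{HMQS} and \cite{MS}. For $n\geq 2$ it is never an equality, although the powers of
the maximal ideal of a regular ring show that the constant $n!$ cannot be lowered.

These powers suggest what the sharp statement should be. Put
\[
 P(t)=t(t+1)\cdots(t+n-1)=\sum_{i=0}^{n-1}s_it^{n-i}.
\]
If $R$ is regular, then $e(\m^d)=d^n$ and $n!\,\ell(R/\m^d)=P(d)$. Huneke, Smirnov and
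Validashti \cite{HSV} study the conjectural inequalities
\begin{align}
 P\big(e(I)^{1/n}\big)&\leq n!\,e(R)\,\ell(R/I),\label{E:root}\\
 \sum_{i=0}^{n-1}s_i\,e_i(\m|I)&\leq n!\,e(R)\,\ell(R/I),\label{E:mixed}
\end{align}
where the $e_i(\m|I)$ are the mixed multiplicities. They prove the weaker bound
$e(\m I)\leq n!\,e(R)\,\ell(R/I)$ for $n\geq4$. They also propose a companion of
\eqref{E:mixed} for the number of generators of an integrally closed ideal (see also
\cite{DS}), and prove it in dimension three. To our knowledge, all three sharp
inequalities were known only in low dimension.

We prove them in all dimensions. They follow from a stronger statement in which no limit
is taken. Define the real number $\rho(I)\geq 1$ by $n!\,\ell(R/I)=P(\rho(I))$. We show
that in a regular local ring
\begin{equation}\label{E:main}
 \rho(IJ)\leq\rho(I)+\rho(J).
\end{equation}
This is an analogue for colengths of the inequality
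$e(IJ)^{1/n}\leq e(I)^{1/n}+e(J)^{1/n}$ of Teissier \cite{Te} and Rees and Sharp
\cite{RS}.

Sorting monomials by their first variable resembles the decomposition with which
Sinefakopoulos \cite{Sin} builds
polyhedral resolutions of Borel fixed ideals. We use this sorting to count the monomials outside
such an ideal. The count shows that the colon by the first variable lowers $\rho$ by at
least one, and this allows us to prove \eqref{E:main} by induction. The paper is
arranged as follows.

In Section 2, we fix the notation, recall the decomposition, and state the results that
we quote.

In Section 3, we prove \eqref{E:main} and find its cases of equality, first for Borel
fixed ideals (theorem \ref{T:borel}) and then in regular local rings (theorem
\ref{T:regular}). Theorem \ref{T:general} treats arbitrary Noetherian local rings, and
corollary \ref{C:HSV} gives \eqref{E:root} and \eqref{E:mixed}. There is no assumption
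on the characteristic.

Finally, in Section 4, we prove the inequality for the number of generators and a sharp
lower bound for the colengths in a graded family of ideals.

\section{Notation-Preliminaries}

\subsection{The radius of an ideal}

Let $B_0(t)=1$ and
\[
 B_n(t)=\binom{t+n-1}{n}=\frac{t(t+1)\cdots(t+n-1)}{n!}\qquad(n\geq1).
\]
For $n\geq1$, the function $B_n$ is a convex increasing bijection of $[0,\infty)$, with
positive derivative and with $B_n(1)=1$. We have
\begin{equation}\label{E:pascal}
 B_n(t)-B_n(t-1)=B_{n-1}(t)\qquad\text{and}\qquad \sum_{j=0}^nB_j(t)=B_n(t+1).
\end{equation}
Let $R$ be a Noetherian local ring or a polynomial ring over a field, of dimension
$n\geq1$. The \emph{radius} of an ideal $I$ of finite colength is the real number
$\rho(I)\geq0$ given by
\[
 \ell(R/I)=B_n(\rho(I)).
\]
It is always computed with the dimension of the ring in which the ideal lies. The unit
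ideal has radius $0$, and a proper ideal has radius at least $1$. In a regular local
ring, $\rho(\m^d)=d$.

\subsection{Borel fixed ideals}

Let $S=\Bbbk[x_1,\dots,x_n]$ and $\n=(x_1,\dots,x_n)$. In examples the variables are
$a,b,c$. We call a monomial ideal $I$ \emph{Borel fixed} if $x_j\mathbf u\in I$ implies
$x_i\mathbf u\in I$ for all monomials $\mathbf u$ and all $i<j$. For $1\leq k\leq n$ put
\[
 S^{(k)}=\Bbbk[x_k,\dots,x_n]\qquad\text{and}\qquad I^{(k)}=I\cap S^{(k)}.
\]
If $I$ is Borel fixed, then so are $I:x_1$ and the ideals $I^{(k)}\subseteq S^{(k)}$.
Let $n\geq2$ and let $I$ be any monomial ideal of finite colength. Sorting the monomials
outside $I$ by whether $x_1$ divides them, we get
\begin{equation}\label{E:split}
 \ell(S/I)=\ell\big(S^{(2)}/I^{(2)}\big)+\ell\big(S/(I:x_1)\big).
\end{equation}

In \cite{Sin}, the polyhedral complex $P_{d+1}(x_1,\dots,x_n)$ that resolves $\n^{d+1}$
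comes from the decomposition
\[
 \n^{d+1}=\sum_{k=1}^n(x_1,\dots,x_k)(x_k,\dots,x_n)^d.
\]
One attaches, for $k=1,\dots,n$, the product of the simplex on $x_1,\dots,x_k$ with
$P_d(x_k,\dots,x_n)$. The vertices that are new at step $k$ are the monomials
$x_k\mathbf u$ with $\mathbf u\in S^{(k)}$ of degree $d$, and $x_k\mathbf u$ lies in a
simplex with vertices $x_1\mathbf u,\dots,x_k\mathbf u$. A Borel fixed ideal that misses
the first vertex of this simplex misses all of them. Sorting all monomials in the same
way, by their first variable, gives the partition
\begin{equation}\label{E:stair}
 \operatorname{Mon}(S)=\{1\}\sqcup\bigsqcup_{k=1}^n x_k\operatorname{Mon}(S^{(k)}),
\end{equation}
where $\operatorname{Mon}$ denotes the set of monomials.

\subsection{Results from commutative algebra}

A homogeneous ideal and its initial ideal have the same Hilbert function, and
$\operatorname{in}(I)\operatorname{in}(J)\subseteq\operatorname{in}(IJ)$. We also need
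generic initial ideals (see \cite[Section 15.9]{Eis}).

\begin{thm}[Galligo]\label{T:gin}
Let $\operatorname{char}\Bbbk=0$, let $I\subseteq S$ be homogeneous, and fix a term
order with $x_1>\dots>x_n$. Then $\operatorname{in}(gI)$ is Borel fixed for all $g$ in a
nonempty Zariski open subset of $GL_n(\Bbbk)$.
\end{thm}

Now let $I$ be an $\m$-primary ideal of a Noetherian local ring $(R,\m)$ of dimension
$n\geq1$. Recall that $e(I)=\lim_{d\to\infty} n!\,\ell(R/I^d)/d^n$ and $e(R)=e(\m)$. The
mixed multiplicities are determined by
\begin{equation}\label{E:mixdef}
 e(\m^aI^b)=\sum_{i=0}^n\binom ni e_i(\m|I)\,a^ib^{n-i}\qquad(a,b\geq1).
\end{equation}
The extension $R\to R[y]_{\m R[y]}$ preserves dimension, colengths, mixed
multiplicities, numbers of generators and integral closedness \cite[Section 8.4]{SH}. So
we may take the residue field to be infinite when needed. In that case there is a
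parameter ideal $\q$ with $e(\q)=e(R)$, namely a minimal reduction of $\m$.

\begin{thm}[Teissier, Rees--Sharp]\label{T:RS}
For $0\leq i\leq n$ we have $e_i(\m|I)^n\leq e(R)^i\,e(I)^{n-i}$.
\end{thm}

\begin{thm}[Risler--Teissier]\label{T:RT}
Let $n\geq2$ and let $R/\m$ be infinite. There is a nonempty Zariski open subset of
$\m/\m^2$ such that, for $z\in\m$ with class in this subset, the ring $\bar R=R/(z)$ has
dimension $n-1$ and $e_i(\m\bar R|I\bar R)=e_{i+1}(\m|I)$ for $0\leq i\leq n-1$.
\end{thm}

Both theorems can be found in \cite[Chapter 17]{SH}. They are not used in the proof of
\eqref{E:root} or \eqref{E:main}.

\section{Colengths of products}

\subsection{Three lemmas}

The first lemma is the count announced in the introduction.

\begin{lemma}\label{L:borel}
If $I\subsetneq S$ is a Borel fixed ideal of finite colength, then
\[
 \rho(I)\geq\rho(I:x_1)+1.
\]
\end{lemma}

\noindent\textbf{Proof}: We use induction on the colength, for all $n$ at once. Put
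$K=I:x_1$ and $r=\rho(K)$. If $K=S$, the claim is that $\rho(I)\geq1$, which is true.
Otherwise $K$ is a proper Borel fixed ideal of smaller colength than $I$, and the same
holds for every $K^{(k)}$.

Let $k<n$ and $t=\rho(K^{(k)})$. Applying \eqref{E:split} and the inductive hypothesis
to $K^{(k)}$, we find
\[
 \ell\big(S^{(k+1)}/K^{(k+1)}\big)\geq B_{n-k+1}(t)-B_{n-k+1}(t-1)=B_{n-k}(t).
\]
Thus $\rho(K^{(k+1)})\geq\rho(K^{(k)})$, and so $\rho(K^{(k)})\geq r$ for all $k$.

If $\mathbf u$ is a monomial of $S^{(k)}$ outside $K^{(k)}$, then $x_1\mathbf u\notin I$,
and hence $x_k\mathbf u\notin I$. Therefore \eqref{E:stair} and \eqref{E:pascal} give
\[
 \ell(S/I)\geq1+\sum_{k=1}^n\ell\big(S^{(k)}/K^{(k)}\big)
 \geq\sum_{j=0}^nB_j(r)=B_n(r+1).
\]
This says that $\rho(I)\geq r+1$.\qed

\begin{rems}
1) Lemma \ref{L:borel} is a form of the Kruskal--Katona and Macaulay theorems with real
binomial coefficients, due to Lov\'asz and to Bj\"orner, Frankl and Stanley \cite{BFS}.
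In the language of shifted families, the induction is that of Frankl \cite{Fr}.

2) The lemma fails for general monomial ideals. For $I=(a^2,b^2)$ in $\Bbbk[a,b]$ we have
$\rho(I)=2.37\ldots$ and $\rho(I:a)=\rho(I:b)=1.56\ldots$.
\end{rems}

The other two lemmas are numerical. Fix $n\geq2$. For real numbers $t\geq\delta\geq1$,
define $\varphi(t,\delta)>0$ by
\begin{equation}\label{E:phi}
 B_{n-1}\big(\varphi(t,\delta)\big)=B_n(t)-B_n(t-\delta).
\end{equation}
Then $\varphi(t,1)=t$, and $\varphi$ is increasing in $\delta$. By \eqref{E:split}, if a
monomial ideal $I$ has radius $t$ and $I:x_1$ has radius $t-\delta$, then $I^{(2)}$ has
radius $\varphi(t,\delta)$.

\begin{lemma}\label{L:mono}
For fixed $\delta>1$, the function $t\mapsto\varphi(t,\delta)/t$ is strictly increasing
on $[\delta,\infty)$.
\end{lemma}

\noindent\textbf{Proof}: Write $F=B_n$ and $f=B_{n-1}$. From \eqref{E:phi} we get
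$f'(\varphi)\,\partial\varphi/\partial t=F'(t)-F'(t-\delta)$. So it suffices to prove
\begin{equation}\label{E:goal}
 t\big(F'(t)-F'(t-\delta)\big)-\varphi f'(\varphi)>0\qquad\text{for }1<\delta\leq t.
\end{equation}
We now fix $t>1$ and use $D=F(t)-F(t-\delta)$ as the variable in place of $\delta$. For
$f(t)\leq D\leq F(t)$, the equations
\[
 F(v)=F(t)-D\qquad\text{and}\qquad f(\varphi)=D
\]
define smooth functions $v$ and $\varphi$ of $D$, with $0\leq v\leq t-1$ and
$\varphi\geq t$. The left side of \eqref{E:goal} is
\[
 H(D)=t\big(F'(t)-F'(v)\big)-\varphi f'(\varphi).
\]
The value $\delta=1$ corresponds to $D_0=f(t)$, where $v=t-1$ and $\varphi=t$. By
\eqref{E:pascal}, $H(D_0)=0$. We will show that $H'(D_0)>0$ and that $H$ is convex,
which proves \eqref{E:goal}. Since $dv/dD=-1/F'(v)$ and $d\varphi/dD=1/f'(\varphi)$, we
have
\begin{equation}\label{E:Hprime}
 H'(D)=t\,\frac{F''(v)}{F'(v)}-1-\varphi\,\frac{f''(\varphi)}{f'(\varphi)}.
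\end{equation}

First let $D=D_0$, and put
\[
 \sigma=\sum_{i=0}^{n-2}\frac1{t+i},\qquad \tau=\sum_{i=0}^{n-2}\frac1{(t+i)^2}.
\]
Then $f'(t)=\sigma f(t)$ and $f''(t)=(\sigma^2-\tau)f(t)$. Differentiating the
polynomial identity $nF(t-1)=(t-1)f(t)$, we get, with $v=t-1$,
\[
 nF'(v)=(1+v\sigma)f(t),\qquad nF''(v)=\big(2\sigma+v(\sigma^2-\tau)\big)f(t).
\]
Hence
\[
 H'(D_0)=\frac{t(\sigma-v\tau)}{1+v\sigma}-\frac{\sigma-t\tau}{\sigma}
        =\frac{\sigma^2-(\sigma-t\tau)}{\sigma(1+v\sigma)}.
\]
For $0\leq i\leq n-2$, each of the first $i+1$ terms of $\sigma$ is at least $1/(t+i)$,
so $i/(t+i)<\sigma$. It follows that
\[
 \sigma-t\tau=\sum_{i=0}^{n-2}\frac{i}{(t+i)^2}<\sigma^2,
\]
and thus $H'(D_0)>0$.

Next let $D$ be arbitrary. By Rolle's theorem, the roots of $F'$ are
$-\alpha_1,\dots,-\alpha_{n-1}$ and those of $f'$ are $-\beta_1,\dots,-\beta_{n-2}$,
where $\alpha_j$ and $\beta_j$ lie in $(j-1,j)$. So \eqref{E:Hprime} reads
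\[
 H'(D)=\sum_{j=1}^{n-1}\frac{t}{v+\alpha_j}-1-\sum_{j=1}^{n-2}\frac{\varphi}{\varphi+\beta_j},
\]
and therefore
\begin{equation}\label{E:Hsecond}
 H''(D)=\frac1{F'(v)}\sum_{j=1}^{n-1}\frac t{(v+\alpha_j)^2}
       -\frac1{f'(\varphi)}\sum_{j=1}^{n-2}\frac{\beta_j}{(\varphi+\beta_j)^2}.
\end{equation}
Put $\kappa=(n-1)/(t+n-1)$. As $v+\alpha_j\leq t+j-1$, we have
\[
 \sum_{j=1}^{n-1}\frac t{(v+\alpha_j)^2}\geq\sum_{j=1}^{n-1}\frac t{(t+j-1)(t+j)}=\kappa.
\]
The convexity of $F$ gives $F'(v)\leq F'(t-1)\leq F(t)-F(t-1)\leq D$. So the first term
of \eqref{E:Hsecond} is at least $\kappa/D$. On the other hand,
$\beta_j/(\varphi+\beta_j)\leq\kappa$, because $\beta_j\leq n-1$ and $\varphi\geq t$.
Hence
\[
 \sum_{j=1}^{n-2}\frac{\beta_j}{(\varphi+\beta_j)^2}
 \leq\kappa\sum_{j=1}^{n-2}\frac1{\varphi+j-1}
 \leq\kappa\,\frac{f'(\varphi)}{f(\varphi)}=\frac{\kappa f'(\varphi)}{D}.
\]
So the term subtracted in \eqref{E:Hsecond} is at most $\kappa/D$, and
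$H''(D)\geq0$.\qed

\begin{lemma}\label{L:glue}
Let $\delta\geq\varepsilon\geq1$, $s\geq\delta$ and $t\geq\varepsilon$. Then
\[
 B_{n-1}\big(\varphi(s,\delta)+\varphi(t,\varepsilon)\big)+B_n(s+t-\delta)\leq B_n(s+t),
\]
and the inequality is strict if $\delta>1$.
\end{lemma}

\noindent\textbf{Proof}: By lemma \ref{L:mono} and the identity $\varphi(t,1)=t$,
\[
 \varphi(s,\delta)\leq\frac s{s+t}\,\varphi(s+t,\delta),\qquad
 \varphi(t,\varepsilon)\leq\frac t{s+t}\,\varphi(s+t,\varepsilon)
 \leq\frac t{s+t}\,\varphi(s+t,\delta).
\]
The first of these inequalities is strict if $\delta>1$. Now add them, apply $B_{n-1}$,
and use \eqref{E:phi}.\qed

\begin{ex}
For $n=2$, formula \eqref{E:phi} gives
$\varphi(t,\delta)/t=\delta-\delta(\delta-1)/(2t)$. This would be decreasing in $t$ for
$0<\delta<1$. So the bound of lemma \ref{L:borel} is exactly the one that we need.
\end{ex}

\subsection{Products of Borel fixed ideals}

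We can now prove \eqref{E:main} in the case to which the others will be reduced.

\begin{thm}\label{T:borel}
Let $I,J\subseteq S$ be Borel fixed ideals of finite colength. Then
$\rho(IJ)\leq\rho(I)+\rho(J)$. If $n\geq2$, both ideals are proper and equality holds,
then $I$ and $J$ are powers of $\n$.
\end{thm}

\noindent\textbf{Proof}: We use induction on $n$ and, for fixed $n$, on
$\ell(S/I)+\ell(S/J)$. The statement is clear if $n=1$ or if one of the ideals is $S$.
In the remaining case put
\[
 s=\rho(I),\quad t=\rho(J),\quad \delta=s-\rho(I:x_1),\quad\varepsilon=t-\rho(J:x_1).
\]
By lemma \ref{L:borel}, $s\geq\delta\geq1$ and $t\geq\varepsilon\geq1$. By symmetry we
may assume that $\delta\geq\varepsilon$. The ideals $I^{(2)}$ and $J^{(2)}$ have radii
$\varphi(s,\delta)$ and $\varphi(t,\varepsilon)$. Moreover,
\[
 (IJ)^{(2)}=I^{(2)}J^{(2)}\qquad\text{and}\qquad IJ:x_1\supseteq(I:x_1)J.
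\]
Thus \eqref{E:split}, the inductive hypotheses and lemma \ref{L:glue} give
\begin{align*}
 \ell(S/IJ)&\leq\ell\big(S^{(2)}/I^{(2)}J^{(2)}\big)+\ell\big(S/(I:x_1)J\big)\\
 &\leq B_{n-1}\big(\varphi(s,\delta)+\varphi(t,\varepsilon)\big)+B_n(s-\delta+t)\\
 &\leq B_n(s+t).
\end{align*}

Suppose that equality holds. Then $\delta=\varepsilon=1$ by lemma \ref{L:glue}, and the
pair $I:x_1$, $J$ also gives equality. By induction, $I:x_1=\n^{d-1}$ for some integer
$d\geq1$, where $\n^0=S$. Hence $s=d$ and $x_1^{d-1}\notin I$. Since $I$ is Borel fixed,
it contains no monomial of degree $d-1$, and so $I\subseteq\n^d$. The colengths agree, so
$I=\n^d$. As $\delta=\varepsilon$, the same argument applies to $J$.\qed

\begin{cor}\label{C:homog}
Theorem \ref{T:borel} holds for all homogeneous ideals of finite colength in $S$, over
any field.
\end{cor}

\noindent\textbf{Proof}: We change the pair $I,J$ in three steps. First we pass to
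initial ideals. Next we take the ideals generated by the same monomials over
$\mathbb C$. Finally we pass to $\operatorname{in}(gI)$ and $\operatorname{in}(gJ)$,
where $g$ is chosen by theorem \ref{T:gin} so that both are Borel fixed. Each step keeps
the Hilbert functions of the two ideals, and no step lowers the colength of their
product. So the inequality follows from theorem \ref{T:borel}. The statement on equality
follows too, because $\n^d$ is determined by its Hilbert function.\qed

\subsection{Regular local rings}

Let $(R,\m)$ be a Noetherian local ring, let $\q$ be an $\m$-primary ideal, and let
$G=\bigoplus_{i\geq0}\q^i/\q^{i+1}$. An $\m$-primary ideal $I$ has the ideal of initial
forms
\[
 I^*=\bigoplus_{i\geq0}\big((I\cap\q^i)+\q^{i+1}\big)/\q^{i+1}\subseteq G,
\]
and we have
\begin{equation}\label{E:star}
 \ell(G/I^*)=\ell(R/I)\qquad\text{and}\qquad I^*J^*\subseteq(IJ)^*.
\end{equation}
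The use of initial forms and monomial ideals in this subject goes back to \cite{Lech}
and \cite{Mum}.

\begin{thm}\label{T:regular}
Let $(R,\m)$ be a regular local ring of dimension $n\geq1$, and let $I$ and $J$ be
$\m$-primary ideals. Then
\begin{itemize}
\item[(a)] $\rho(IJ)\leq\rho(I)+\rho(J)$,
\item[(b)] $\ell(R/I^d)\leq B_n\big(d\rho(I)\big)$ for all $d\geq1$, and
\item[(c)] $e(I)\leq\rho(I)^n$.
\end{itemize}
For $n\geq2$, equality holds in (a) if and only if $I$ and $J$ are powers of $\m$, and
in (c) if and only if $I$ is a power of $\m$.
\end{thm}

\noindent\textbf{Proof}: Take $\q=\m$, so that $G=S$ with $\Bbbk=R/\m$. By
\eqref{E:star} and corollary \ref{C:homog},
\[
 \rho(IJ)\leq\rho(I^*J^*)\leq\rho(I^*)+\rho(J^*)=\rho(I)+\rho(J).
\]
This is (a). Part (b) follows by induction on $d$, and (c) by letting $d\to\infty$.

Powers of $\m$ clearly give equality. Conversely, let $n\geq2$. Equality in (a) forces
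$I^*=\n^d$ for some $d$. Then $I\subseteq\m^d$, and comparing colengths gives $I=\m^d$.
The same applies to $J$. If equality holds in (c), then
\[
 (2\rho(I))^n=e(I^2)\leq\rho(I^2)^n\leq(2\rho(I))^n,
\]
so equality holds in (a) with $J=I$.\qed

\begin{ex}
Let $I=(a^2,ab,b^2,ac,bc,c^3)$ in $\Bbbk[[a,b,c]]$. The colength is $5$, so
$\rho(I)=2.21\ldots$. Lech's inequality gives $e(I)\leq30$, while (c) gives
$e(I)\leq10$. The Newton polyhedron shows that $e(I)=9$.
\end{ex}

\begin{rem}
Part (a) characterizes regular local rings, since for $I=J=\m$ it says that
$\ell(R/\m^2)\leq n+1$.
\end{rem}

\subsection{Noetherian local rings}

In a singular ring the same bounds hold with a constant factor.

\begin{thm}\label{T:general}
Let $(R,\m)$ be a Noetherian local ring of dimension $n\geq1$.
\begin{itemize}
\item[(a)] If $\q$ is a parameter ideal and $I_1,\dots,I_r$ are $\m$-primary ideals, then
\[
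 \ell(R/I_1\cdots I_r)\leq\ell(R/\q)\,B_n\big(\rho(I_1)+\dots+\rho(I_r)\big).
\]
\item[(b)] Every $\m$-primary ideal $I$ satisfies $e(I)\leq e(R)\rho(I)^n$. Equivalently,
\[
 P\left(\Big(\frac{e(I)}{e(R)}\Big)^{1/n}\right)\leq n!\,\ell(R/I).
\]
\end{itemize}
\end{thm}

\noindent\textbf{Proof}: The $n$ generators of $\q$ give a graded surjection from
$T=(R/\q)[x_1,\dots,x_n]$ onto $G$. Let $S=T/\m T$, a polynomial ring over $R/\m$. For an
$\m$-primary ideal $I$, let $\tilde I$ be the preimage of $I^*$ in $T$, and let $I'$ be
the image of $\tilde I$ in $S$. Then $I'$ is a proper homogeneous ideal, and
$\ell(S/I')\leq\ell(T/\tilde I)=\ell(R/I)$. Thus $\rho(I')\leq\rho(I)$.

The ideal $\m$ acts on $G$ through $R/\q$, hence nilpotently. Consider the graded
$S$-module
\[
 M=\bigoplus_{j\geq0}\m^jG/\m^{j+1}G,
\]
with the grading inherited from $G$. It is generated by its part of degree zero, which
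has dimension $\ell(R/\q)$. It has the same Hilbert function as $G$, so its rank over $S$
is $e(\q)$. For an ideal $K\subseteq T$ of finite colength, the right exactness of
$-\otimes_TT/K$ gives $\ell(G/KG)\leq\ell(M/KM)$. Taking
$K=\tilde I_1\cdots\tilde I_r$ and using \eqref{E:star}, we obtain
\begin{equation}\label{E:module}
 \ell(R/I_1\cdots I_r)\leq\ell(G/I_1^*\cdots I_r^*)\leq\ell(M/I_1'\cdots I_r'M).
\end{equation}
The last length is at most $\ell(R/\q)\,\ell(S/I_1'\cdots I_r')$, so (a) follows from
corollary \ref{C:homog}.

For (b), we may assume that $R/\m$ is infinite and that $e(\q)=e(R)$. In
\eqref{E:module} take all the ideals equal to $I$, multiply by $n!/r^n$, and let
$r\to\infty$. The multiplicity of $I'$ on $M$ is $\operatorname{rank}(M)\,e(I')$, so
$e(I)\leq e(R)\,e(I')$. Theorem \ref{T:regular}(c), applied in $S_\n$, gives
$e(I')\leq\rho(I')^n\leq\rho(I)^n$.\qed

\begin{cor}\label{C:HSV}
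The inequalities \eqref{E:root} and \eqref{E:mixed} hold for every $\m$-primary ideal in
every Noetherian local ring of dimension $n\geq1$.
\end{cor}

\noindent\textbf{Proof}: Write $\rho=\rho(I)$. Since $P(\lambda t)\leq\lambda^nP(t)$ for
$\lambda\geq1$ and $t\geq0$, theorem \ref{T:general}(b) gives
\[
 P\big(e(I)^{1/n}\big)\leq P\big(e(R)^{1/n}\rho\big)\leq e(R)P(\rho)=n!\,e(R)\,\ell(R/I).
\]
Together with theorem \ref{T:RS}, it also gives $e_i(\m|I)\leq e(R)\rho^{n-i}$. As the
$s_i$ are positive, the left side of \eqref{E:mixed} is at most $e(R)P(\rho)$.\qed

\begin{rems}
1) Theorem \ref{T:general}(b) is an equality for $I=\m$ in every ring. When $n\geq2$ and
$e(R)>1$, it is stronger than \eqref{E:root}.

2) If $R$ is Cohen--Macaulay, then $\ell(R/\q)=e(\q)$. So the factor $\ell(R/\q)$ in (a)
may be replaced by $e(R)$.

3) The bounds on $e_i(\m|I)$ and \eqref{E:mixdef} give $e(\m I)\leq e(R)(\rho+1)^n$. For
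$\rho\geq1$ we have $(\rho+1)^3<\rho(\rho+2)(\rho+3)$, so $(\rho+1)^n<P(\rho)$ for
$n\geq4$. This recovers the bound on $e(\m I)$ proved in \cite{HSV}.
\end{rems}

\section{Generators and graded families}

Let $\mu(I)$ be the minimal number of generators of $I$. Dao and Smirnov \cite{DS} bound
$\mu(I)$ from below, for integrally closed $I$, by applying Lech's inequality on a
general hyperplane section. This rests on the $\m$-fullness of such ideals \cite{Wa}. The
same method, with corollary \ref{C:HSV} in place of Lech's inequality, gives the sharp
bound mentioned in the introduction.

\begin{prop}\label{P:gens}
Let $(R,\m)$ be a Noetherian local ring of dimension $n\geq2$, and let $I$ be an
integrally closed $\m$-primary ideal. Then
\[
 \sum_{i=0}^{n-1}s_i\,e_{i+1}(\m|I)\leq(n-1)!\,e(R)\,\mu(I).
\]
Equality holds if $R$ is regular and $I$ is a power of $\m$.
\end{prop}

\noindent\textbf{Proof}: We may assume that $R/\m$ is infinite. The ideal $I$ has
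finitely many Rees valuations, and an element $y$ lies in $I$ if and only if
$\nu(y)\geq\nu(I)$ for each such valuation $\nu$ \cite[Chapter 10]{SH}. The condition
$\nu(z)>\nu(\m)$ defines a proper subspace of $\m/\m^2$. So we can choose $z$ as in
theorem \ref{T:RT} with $\nu(z)=\nu(\m)$ for all these $\nu$. Then $\m I:z=I$. With
$\bar R=R/(z)$, it follows that
\[
 \mu(I)=\ell(R/\m I)-\ell\big(R/(\m I:z)\big)=\ell(\bar R/\m I\bar R).
\]

For an ideal $K$ primary to the maximal ideal of $\bar R$, let $L_K$ be the linear form
on polynomials in $t$ of degree at most $n-1$ given by
$L_K(t^{n-1-i})=e_i(\m\bar R|K)$. By \eqref{E:mixdef},
$e(\m^aK^b)=L_K\big((a+bt)^{n-1}\big)$. The polynomials $(a+bt)^{n-1}$ span the space, so
$L_{\m K}(p(t))=L_K(p(t+1))$ for every $p$ in it. Inequality \eqref{E:mixed} for the
ideal $\m I\bar R$ now reads
\[
 L_{I\bar R}\big((t+1)\cdots(t+n-1)\big)\leq(n-1)!\,e(\bar R)\,\mu(I).
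\]
Here $(t+1)\cdots(t+n-1)=\sum_is_it^{n-1-i}$. By theorem \ref{T:RT}, we have
$L_{I\bar R}(t^{n-1-i})=e_{i+1}(\m|I)$ and $e(\bar R)=e(R)$, which proves the
inequality. For $R$ regular and $I=\m^d$, both sides are $(d+1)\cdots(d+n-1)$.\qed

\medskip

A \emph{graded family} is a sequence of ideals $(I_d)_{d\geq1}$ with
$I_cI_d\subseteq I_{c+d}$. For $\m$-primary ideals in a regular local ring, the limit
below is known to exist by the theory of Okounkov bodies (\cite{LM}, \cite{Cut}). Theorem
\ref{T:regular} gives a short proof of this, together with a bound on every member of
the family.

\begin{prop}
Let $(I_d)$ be a graded family of $\m$-primary ideals in a regular local ring of
dimension $n\geq1$. Then $V=\lim_{d\to\infty}n!\,\ell(R/I_d)/d^n$ exists, and
\[
 \ell(R/I_d)\geq\binom{dV^{1/n}+n-1}{n}\qquad\text{for all }d\geq1.
\]
\end{prop}

\noindent\textbf{Proof}: By theorem \ref{T:regular}(a),
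$\rho(I_{c+d})\leq\rho(I_cI_d)\leq\rho(I_c)+\rho(I_d)$. By Fekete's lemma on subadditive
sequences, $\rho(I_d)/d$ converges to its infimum $\gamma$. Hence
$n!\,\ell(R/I_d)/d^n=P(\rho(I_d))/d^n$ converges to $\gamma^n$, and
$\rho(I_d)\geq d\gamma$ for all $d$.\qed

\begin{ex}
Let $w_1,\dots,w_n$ be positive real numbers. Let $I_d$ be generated by the monomials
$x_1^{a_1}\cdots x_n^{a_n}$ with $\sum a_i/w_i\geq d$, so that $V=w_1\cdots w_n$. Taking
$d=1$, we see that $\sum a_i/w_i<1$ has at least $\binom{w+n-1}{n}$ solutions in
nonnegative integers, where $w$ is the geometric mean of the $w_i$. The bound is attained
when all the $w_i$ are equal to the same integer.
\end{ex}

\end{document}
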